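\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\title{Solitary Double Points and the Algebraic Approximation of Submanifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\App}{\mathrm{App}}
\newcommand{\Ker}{\mathrm{Ker}}
\newcommand{\cl}{\mathrm{cl}}
\newcommand{\co}{\colon\thinspace}
\newtheorem{thmB}{Theorem (Benoist)}[section]
\newtheorem{thm}[thmB]{Theorem}
\newtheorem{prop}[thmB]{Proposition}
\newtheorem{lem}[thmB]{Lemma}
\newtheorem{cor}[thmB]{Corollary}

\begin{document}
\maketitle

\begin{abstract}
We find all dimensions $d$ and codimensions $c$ in which a submanifold of the real locus of a smooth projective variety can be approximated by nonsingular algebraic subsets as soon as its bordism class is algebraic. This happens exactly when $c=1$, or $d<c$, or $c+1$ is a power of $2$ and $d\leq c+1$. The same pairs are those for which the kernel of the Borel--Haefliger map is always generated by subvarieties without real points. This completes work of Benoist \cite{Be}. The proof treats the crossings of conjugate sheets of an algebraic map as a self-intersection manifold up to bordism, a viewpoint also taken for immersions by Eccles and Grant \cite{EG}.
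\end{abstract}

\section{Introduction}

Given a smooth projective variety $X$ of dimension $n=c+d$ over $\R$, with $c,d\geq1$, and a closed $C^\infty$ submanifold $M^d\subseteq X(\R)$, we consider two properties.

\smallskip
\textbf{(A)} Every $C^\infty$ neighbourhood of the inclusion contains an embedding with image $Y(\R)$, for some closed subvariety $Y\subseteq X$ which is smooth along $Y(\R)$.

\textbf{(B)} The inclusion is bordant, as a map of unoriented manifolds, to $g(\R)\co W(\R)\to X(\R)$ for some morphism $g$ from a smooth projective variety $W$ of dimension $d$.

\smallskip
\noindent (Varieties are defined over $\R$ and are equidimensional, but may be reducible. Homology has $\Z_2$ coefficients unless others are named, and $\alpha(m)$ is the number of ones in the binary expansion of $m$.) Resolution of singularities shows that (A) implies (B). The converse is a classical approximation problem of real algebraic geometry (see \cite[\S12.4]{BCR}, \cite{AK2}), and we write $\App(c,d)$ for the assertion that it holds for all $X$ and $M$.

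There is a companion problem for cycles. Subvarieties without real points lie in the kernel of the Borel--Haefliger map \cite{BH}
\[
\cl_\R\co \CH_d(X)\to H_d(X(\R)),
\]
and we write $\Ker(c,d)$ for the assertion that they generate this kernel for all $X$. The best results known on both problems are in \cite{Be}; see the introduction and Theorems 0.4--0.7 there.

\begin{thmB}\label{Ben}
Both $\App(c,d)$ and $\Ker(c,d)$ hold if $d<c$ or $c=1$. If $d\geq c$, then $\App(c,d)$ fails when $\alpha(c+1)=2$, and $\Ker(c,d)$ fails when $\alpha(c+1)\geq2$.
\end{thmB}

Here $\Ker(1,d)$ is due to Br\"ocker \cite{Br}, and the failure of $\Ker(c,d)$ for even $c$ to Kucharz \cite{Ku}. For $d\geq c\geq3$ the theorem leaves the first problem open whenever $\alpha(c+1)\neq2$, and the second whenever $\alpha(c+1)=1$. Benoist points in particular to approximation in codimension $3$. We decide all of the remaining cases.

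\begin{thm}\label{main}
Each of $\App(c,d)$ and $\Ker(c,d)$ holds if and only if
\[
c=1,\qquad\text{or}\qquad d<c,\qquad\text{or}\qquad c+1\text{ is a power of $2$ and }d\leq c+1.
\]
\end{thm}

To our knowledge these are the first positive cases with $d\geq c\geq2$. The difficulty in this range is that the image of an algebraic map acquires unwanted real points, where two conjugate sheets cross. Our approach has a parallel in the treatment of Herbert's formula \cite{He} by Eccles and Grant \cite{EG}. They regard a self-intersection locus as a manifold with a normal structure, up to bordism, and compute with pull-backs in which the non-transverse part contributes an Euler class. Taken up to bordism, the crossings of conjugate sheets give an obstruction which can be altered at will by means of quadrics when $c+1$ is a power of $2$ (\S2). After putting varieties in general position (\S3), we show that there is no other obstruction when $c$ is odd and $d\leq c+1$ (\S4). The theorem is proved in \S5, where the double point formula and a Steenrod square supply the counterexamples.

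\section{Solitary Points}

In this section we define the obstruction and compute it in one family of examples. Until the end of \S5.1 we assume that
\[
c\geq3,\qquad c\leq d\leq c+1.
\]
We write $G$ for the group generated by complex conjugation. The source of a morphism $g\co W\to X$ is always smooth and projective of dimension $d$.

\subsection{Definitions}

The \emph{solitary set} of $g\co W\to X$ and its image are the semialgebraic sets
\[
S(g)=\{w\in W(\C)\setminus W(\R)\mid g(w)\in X(\R)\},\qquad \Gamma(g)=g(S(g)).
\]
We call $g$ \emph{generic} if $g(\C)$ is transverse to $X(\R)$ at every point of $S(g)$, and $S(g)/G\to\Gamma(g)$ is injective. Then $S(g)$ is a manifold of dimension $d-c$.

At a point of transversality the complex rank of $dg$ is at least $n/2>d-1$, so $g$ is unramified there. Taking imaginary parts maps the tangent space of the sheet onto that of $X(\R)$, so the sheet is also transverse to its conjugate.

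Suppose that $W(\R)=\emptyset$. Then $G$ acts freely on $W(\C)$, so $g(\C)$ is equivariantly homotopic to a map transverse to $X(\R)$. The preimage of $X(\R)$ modulo $G$ is a closed $(d-c)$-manifold mapping to $X(\R)$, well defined up to bordism. We denote its class by
\[
\delta(g)\in H_{d-c}(X(\R)).
\]
This is additive under disjoint union, and equals $[\Gamma(g)]$ if $g$ is generic.

\subsection{Quadrics}

Let $\Lambda\subseteq H_{d-c}(X(\R))$ be the subgroup generated by the classes $[C(\R)]$, where $C\subseteq X$ is a closed subvariety of dimension $d-c$ which is smooth along $C(\R)$.

\begin{prop}\label{quad}
If $c+1$ is a power of $2$, every element of $\Lambda$ equals $\delta(g)$ for some $g\co W\to X$ with $W(\R)=\emptyset$ and $g_*[W]=0\in\CH_d(X)$.
\end{prop}
\begin{proof}
Let $Q$ be the quadric $t_0^2+\dots+t_{c+1}^2=0$. Then $Q(\C)$ is the Grassmannian of oriented $2$-planes in $\R^{c+2}$, and conjugation reverses orientation. Let $\lambda$ be the line bundle of the double cover $Q(\C)\to Q(\C)/G$, and put $u=w_1(\lambda)$. By Pieri's formula, $u^{2c}$ evaluates on $Q(\C)/G$ to the Catalan number $\frac1{c+1}\binom{2c}c$. This is odd because $c+1$ is a power of $2$.

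Given $C$ as above, with normalisation $\widetilde C$, let $g$ be the composite $Q\times\widetilde C\to\widetilde C\to X$. Its source has no real points, and $g_*[Q\times\widetilde C]=0$. The preimage of $X(\R)$ is the clean intersection $Q(\C)\times C(\R)$. Now $G$ acts by $-1$ on the normal bundle $iTX(\R)$ of $X(\R)$. So the excess bundle on $Q(\C)/G\times C(\R)$ is $\lambda\otimes\nu$, where $\nu$ is the normal bundle of $C(\R)$ in $X(\R)$, of rank $2c$. Its mod $2$ Euler class is $u^{2c}+u^{2c-1}w_1(\nu)$. Integrating over $Q(\C)/G$ gives $\delta(g)=[C(\R)]$.
\end{proof}

\section{Residual Varieties}

We now describe a way of moving morphisms to $X$. It is a form of the relative Nash--Tognoli construction \cite{AK1}, \cite{BT}. Its repeated use to reach general position is modelled on the linkage arguments of Hironaka \cite{Hi} and Benoist \cite{Be}.

\subsection{The construction}

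Let $F=\PP^m\times\Gr$, where $m\geq4$ is even and $\Gr$ is a Grassmannian, possibly a point. We put
\[
V=X\times F,\qquad f=\dim F,\qquad r=c+f,\qquad K=X(\R)\times F(\C),
\]
and write $\pi\co V\to X$ for the projection.

\begin{lem}\label{NT}
Let $g\co W\to X$ be a morphism, and let $j\co M^d\to X(\R)$ be a smooth map bordant to $g(\R)$. Then there exist $F$ as above, a vector bundle $E$ of rank $r$ on $\Gr$, disjoint embeddings $W\subset V$ and $M\subset V(\R)$ lifting $g$ and $j$, and a $C^\infty$ section $\sigma$ of $E$ over $V(\R)$ which vanishes transversely and exactly along $W(\R)\sqcup M$.

If $W(\R)$ and $M$ are empty, we may take $F=\PP^m$, $E=\OO^r$ and $\sigma=(0,\dots,0,1)$.
\end{lem}
\begin{proof}
The last statement is clear. In general, let $N\to X(\R)$ be a bordism between $j$ and $g(\R)$.

Squares of line bundles are trivial over $W(\R)$. Choose a surjection from a large trivial bundle onto an even twist of $T_W$, with kernel $R$. Let $\xi$ be a globally generated even twist of $g^*T_X\oplus R$. Over $W(\R)$ it represents the stable class $TX(\R)-TN$. Its rank $\rho$ may be taken greater than $d+1$, and then it extends to a bundle on $N$ in that stable class. Generating sections of $\xi$, with enough zero sections added, extend to generating sections over $N$. We obtain a morphism $W\to\Gr$ whose real part extends to $N$, and the universal quotient bundle $\gamma$ pulls back to $TX(\R)-TN$ stably.

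Embed $W$ in $\PP^m$, with $m$ even and large, using a sum of squares as the first coordinate. Then $W(\R)\subset\R^m$, and we extend this to an embedding $N\subset\R^m$. Together these maps embed $W$ in $V$ and $N$ in $V(\R)$. The normal bundle of $N$ has rank $r-1>d+1$, and is stably equivalent to
\[
E'=\gamma\oplus T_{\Gr}\oplus\OO^{m+c-1-\rho},
\]
which has the same rank. So the two are isomorphic.

Attach an open collar to $N$ inside $V(\R)$. A tubular neighbourhood gives a section $\sigma'$ of $E'$ near $N$ which vanishes transversely along the collared manifold. Extend it to $V(\R)$, leaving it unchanged on a smaller neighbourhood of $N$. Choose a function $\phi$ which is positive outside that neighbourhood and which, on the collared manifold, is negative inside $N$, positive outside $N$, and vanishes transversely on $\partial N$. Take $E=E'\oplus\OO$ and $\sigma=(\sigma',\phi)$.
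\end{proof}

Fix very ample bundles $\OO_X(1)$ and $\OO_F(1)$, with external product $\OO_V(1)$. Let $v_X$ and $v_F$ be the sums of the squares of bases of their sections, and let $v=v_Xv_F$. We use powers of $v$ to trivialise even powers of $\OO_V(1)$ over $V(\R)$. We use powers of $v_X$ to trivialise even powers of $\OO_X(1)$ over $X(\R)$, and hence over $K$. Consider the real vector space
\[
\HH=H^0(V,\I_W\otimes E(l)).
\]
Here $l$ is a multiple of $4$, so large that $\I_W\otimes E(l-3)$ on $V$ and $E(l-3)$ on $F$ are globally generated.

Since $W$ is smooth, $\sigma$ is a combination, with $C^\infty$ coefficients, of generating sections of an even twist of $\I_W\otimes E$. By the Weierstrass theorem the coefficients may be approximated by quotients $P/v^e$, where $P$ is a form of degree $2e$. Hence, for large $l$, the sections in $\HH$ which lie in a given small $C^\infty$ neighbourhood of $\sigma$ form a non-empty open set $\HH_0$. Each $s\in\HH_0$ vanishes transversely on $V(\R)$, with zero set $W(\R)\sqcup M_s$, where $M_s$ is a small perturbation of $M$.

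Let $b\co\widetilde V\to V$ be the blow-up of $W$, with exceptional divisor $D$. An element $s\in\HH$ is also a section of the globally generated bundle $E(l)(-D)$ on $\widetilde V$. Its zero scheme there is the \emph{residual variety} $W_s$, and we write $g_s\co W_s\to X$ for the projection. The fibre of $W_s$ over $w\in W$ is the projectivised kernel of the normal derivative
\[
ds\co (N_{W/V})_w\to E(l)_w .
\]
For $s\in\HH_0$ this map is invertible along $W(\R)$, and so $W_s(\R)=M_s$.

\subsection{General position}

Write $K^*=K\setminus(V(\R)\cup W(\C))$.

\begin{lem}\label{gen}
Let $B\subseteq W$ be closed. Let $S\subseteq W(\C)\setminus W(\R)$ and $A,A'\subseteq X(\R)$ be semialgebraic sets of dimensions at most $1$, $d$ and $1$ respectively. The following hold for all $s\in\HH$ outside a nowhere dense set.

{\bf (a)} $W_s$ is smooth of dimension $d$. Its part over $W$ has dimension less than $d$, and its part over $B$ has dimension less than $\dim B$ or is empty.

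{\bf (b)} $ds$ is invertible at every point of $S$.

{\bf (c)} The restriction of $s$ to $K^*$ is transverse to zero.

{\bf (d)} If $y\in K^*$ is a zero of $s$, then $\pi(y)\notin A$, and $y,\bar y$ are the only zeros outside $W$ in the fibre of $\pi$ through $y$.

{\bf (e)} No real zero of $s$ outside $W$ lies over $A'$.
\end{lem}
\begin{proof}
Part (a) is Bertini's theorem, since $D$ is a $\PP^{r-1}$-bundle over $W$ and $E$ has rank $r$.

By the choice of $l$, complex sections take arbitrary values at any four points outside $W$, and have arbitrary normal derivatives at any two points of $W$. So vanishing imposes $r$ real conditions on $\HH$ at a real point and $2r$ at a non-real point, and the conditions at two non-conjugate points are independent. Part (c) follows from the semialgebraic Sard theorem. Part (b) holds because singular matrices have real codimension $2$. Part (d) follows from the inequalities
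\[
d+2f<2r,\qquad n+3f<3r,\qquad n+4f<4r,
\]
and part (e) from $1+f<r$.
\end{proof}

By (a), the zero cycle of such an $s$ on $V$ is
\begin{equation}\label{res}
[Z(s)]=[W]+b_*[W_s].
\end{equation}
We write $\equiv$ for equality in $\CH_d(X)$ modulo subvarieties without real points. If $h$ is the class of $\OO_X(1)$, then $2h^c\equiv0$, as we see by cutting $\{v_X=0\}$ with hyperplanes. If $E$ is trivial, $\pi_*[Z(s)]$ is an even multiple of $h^c$. So in that case
\begin{equation}\label{class}
g_{s*}[W_s]\equiv-g_*[W].
\end{equation}

\begin{prop}\label{move}
Let $g\co W\to X$ be a morphism and $A\subseteq X(\R)$ a semialgebraic set of dimension at most $d$. There is a generic morphism $g'\co W'\to X$ such that $g'(\R)$ is bordant to $g(\R)$ and $\Gamma(g')\cap A=\emptyset$. If $W(\R)=\emptyset$, we may also arrange that
\[
W'(\R)=\emptyset,\qquad \delta(g')=\delta(g),\qquad g'_*[W']\equiv\pm g_*[W].
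\]
\end{prop}
\begin{proof}
Suppose that $B\subseteq W$ is closed and that $S=S(g)\setminus B(\C)$ has dimension at most $1$; to begin with, take $B=W$. Apply \S3.1 with $j=g(\R)$, and choose $s\in\HH_0$ as in Lemma \ref{gen}. Then $g_s(\R)$ is homotopic to $g(\R)$. Let $B'$ be the part of $W_s$ over $B$, which has smaller dimension than $B$. Since $ds$ is invertible along $W(\R)\cup S$, the set $S(g_s)\setminus B'(\C)$ lies in $K^*$. By (c) it has dimension at most $d-c\leq1$.

After at most $d+1$ such steps, $B$ is empty. One further step gives $S(g_s)\subseteq K^*$. Then (c) and (d) say that $g_s$ is generic and that $\Gamma(g_s)$ avoids $A$.

If $W(\R)=\emptyset$, we use the last statement of Lemma \ref{NT} at each step, so that the last component of $s$ is positive on $V(\R)$. In view of \eqref{class}, it remains to show that $\delta(g_s)=\delta(g)$. Let $V^\circ=(V(\C)\setminus V(\R))/G$. Intersecting with the closed submanifold $(K\setminus V(\R))/G$ and applying $\pi$ gives a homomorphism
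\[
H_{2d}(V^\circ)\to H_{d-c}(X(\R)).
\]
By \eqref{res} it takes the class of $Z(s)$ to $\delta(g)+\delta(g_s)$. That class is dual to the compactly supported Euler class of $\OO(l)^r$ defined by $s$. Positivity is a convex condition, so we may compute this Euler class from a section whose last component is $v^{l/2}$ and whose other components are general. The zero cycle of that section is divisible by $2$, because $l/2$ is even. Hence the class vanishes.
\end{proof}

\section{Cancelling Solitary Points}

For $x\in X(\R)$, the restriction $s_x$ of a section $s$ to the fibre over $x$ is an element of the real vector space
\[
U=H^0(F,\F),\qquad \F=E(l)|_F.
\]
In this section we find the obstruction to removing solitary points by varying the map $x\mapsto s_x$. The use of Thom spaces over homotopy fibres comes from intersection theory \cite{HQ}, \cite{KW}.

Let $U_1\subset U$ be the open set of sections without zeros in $F(\C)$. Let $U_0$ be the open set of sections which have no real zero and whose zero scheme has length at most $2$. Thus $\Sigma=U_0\setminus U_1$ consists of the sections whose zeros are a single conjugate pair $t,\bar t$. These zeros are \emph{non-degenerate}, meaning that the derivative of the section is injective there.

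\begin{prop}\label{htpy}
Let $c$ be odd. Then $\Sigma$ is a closed submanifold of $U_0$ of codimension $2c$, and $U_0$ and $U_1$ are simply connected. The group $\pi_i(U_0,U_1)$ vanishes for $i<2c$ and for $i=2c+1$. Intersection with $\Sigma$ gives an isomorphism $\pi_{2c}(U_0,U_1)\cong\Z_2$.
\end{prop}
\begin{proof}
Sections of $\F$ can be prescribed on any subscheme of length at most $4$, so all the conditions below have their expected codimensions. The set $\mathcal R$ of sections with a real zero has codimension $c$ in $U$. Having a non-real zero is a condition of codimension $2c$. The complement of $U_0$ in $U\setminus\mathcal R$ has codimension at least $4c$. Hence $U_0$ and $U_1$ are simply connected, and the pair is $(2c-1)$-connected.

For non-real $t$, let $U_t\subset U$ be the subspace of sections vanishing at $t$. The set
\[
\widetilde\Sigma=\{(u,t)\mid u\in\Sigma,\ u(t)=0\}
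\]
is open in the vector bundle over $F(\C)\setminus F(\R)$ with fibres $U_t$, and its complement has codimension at least $3$. Since $F(\C)$ is simply connected and $f\geq4$, it follows that $\widetilde\Sigma$ is simply connected and that $\pi_2(\widetilde\Sigma)\to\pi_2(F(\C))$ is onto.

The projection $\widetilde\Sigma\to U_0$ is a proper immersion, two-to-one onto $\Sigma$. So $\Sigma$ is a closed submanifold with $\pi_1(\Sigma)=\Z_2$. Its normal bundle $\nu$ pulls back to the complex bundle of rank $c$ with fibres $\F_t/du(T_tF)$. The covering involution acts on this antilinearly, so $\nu$ is non-orientable because $c$ is odd. As $l$ and $m$ are even, $c_1(\F)-c_1(F)$ has odd degree on a line in $\PP^m$. Hence $w_2(\nu)\neq0$ on some $2$-sphere in $\Sigma$.

We claim that $\pi_2(U_t\cap U_0)\to\pi_2(U_0)$ is onto. The target is $\pi_2(U\setminus\mathcal R)$, which vanishes if $c>3$. If $c=3$, it is generated by small spheres linking $\mathcal R$ at sections whose real zero is unique and non-degenerate. Such sections form a connected set, being the complement of a subset of codimension at least $2$ in a vector bundle over the connected manifold $F(\R)$. So any one linking sphere generates. A general section vanishing at $t$ and at a given real point is of this kind, and $U_t$ is transverse to $\mathcal R$ there. This gives a linking sphere in $U_t$, which we may perturb into $U_t\cap U_0$. The claim follows.

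Let $\Sigma'$ be the homotopy fibre of $\Sigma\to U_0$. Since $U_t\cap U_0\subset\Sigma$, the claim shows that $\pi_1(\Sigma')=\pi_1(\Sigma)=\Z_2$. The bundle $\nu$ is stably trivial on $U_t\cap U_0$. So we may correct our $2$-sphere by one in $U_t\cap U_0$ to make it null-homotopic in $U_0$. Thus the pull-back $\nu'$ of $\nu$ to $\Sigma'$ is non-orientable, and is non-trivial on some $2$-sphere.

Let $\Phi$ be the homotopy fibre of $U_1\to U_0$. Pulling back a tubular neighbourhood of $\Sigma$ along the path fibration of $U_0$ identifies the suspension of $\Phi$ with the Thom space $T\nu'$. By Freudenthal's theorem, $\pi_i(U_0,U_1)\cong\pi_i(T\nu')$ for $i\leq2c+1$. Writing $\widetilde\Z$ for the orientation system of $\nu'$, we have
\[
\pi_{2c}(T\nu')=H_0(\Sigma';\widetilde\Z)=\Z_2,\qquad
H_{2c+1}(T\nu';\Z)=H_1(\Z_2;\widetilde\Z)=0.
\]
By Whitehead's exact sequence, $\pi_{2c+1}(T\nu')$ is generated by the composite of the bottom class with the Hopf map $\eta$. This composite is zero, since the Thom space over our $2$-sphere is $S^{2c}\cup_\eta e^{2c+2}$.
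\end{proof}

\begin{cor}\label{cancel}
Let $c$ be odd, let $\Omega$ be an $n$-manifold, and let $u\co\Omega\to U_0$ be smooth and transverse to $\Sigma$. If $u^{-1}(\Sigma)$ is compact and null-homologous in $\Omega$, there is a smooth map $u'\co\Omega\to U_1$ which agrees with $u$ outside a compact set.
\end{cor}
\begin{proof}
Choose a compact $n$-manifold $\Omega_0\subseteq\Omega$ in whose interior $u^{-1}(\Sigma)$ bounds. The obstructions to deforming $u$ into $U_1$ relative to $\partial\Omega_0$ lie in the groups $H^i(\Omega_0,\partial\Omega_0;\pi_i(U_0,U_1))$ with $i\leq n\leq2c+1$. By Proposition \ref{htpy}, the only one is the class Poincar\'e dual to $u^{-1}(\Sigma)$. The resulting map can be smoothed because $U_1$ is open.
\end{proof}

\section{Proving the Theorem}

We first establish the new positive cases. We then give counterexamples with $d=c$ and with $d=c+2$, from which all the other new counterexamples are obtained by taking products.

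\subsection{The positive cases}

\begin{prop}\label{pos}
Suppose that $c+1\geq4$ is a power of $2$ and that $c\leq d\leq c+1$. Let $g\co W\to X$ be a morphism. Then every submanifold $M\subseteq X(\R)$ bordant to $g(\R)$ has property {\rm(A)}. If $W(\R)=\emptyset$, then $g_*[W]\equiv0$.
\end{prop}
\begin{proof}
We prove both assertions together. For the second we take $M=\emptyset$ and use the last statement of Lemma \ref{NT}. By Proposition \ref{move} we may assume that $g$ is generic.

By Propositions \ref{quad} and \ref{move} there are generic morphisms $g_i\co W_i\to X$, for $1\leq i\leq p$, with $W_i(\R)=\emptyset$ and $g_{i*}[W_i]\equiv0$, such that the classes of the manifolds $\Gamma_i=\Gamma(g_i)$ generate $\Lambda$. Choosing them in turn, we make the $\Gamma_i$ disjoint from each other and from $g(W(\C))$.

Apply \S3.1 to $M$ and
\[
W^+=W\sqcup W_1\sqcup\dots\sqcup W_p,
\]
taking $l$ so large that the conditions on it hold for every union of these pieces. Choose $s\in\HH_0$ as in Lemma \ref{gen}, with $S$ the solitary set of $W^+$, with $A=X(\R)\cap\pi(W^+(\C))$, and with $A'=\bigcup\Gamma_i$. Then $ds$ is invertible at every point of $W^+(\C)\cap K$. We may suppose that $\pi$ restricts to an embedding of $M_s$ which is as close as we like to the inclusion of $M$.

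It follows that the derivative of $s$ along $F$ is injective at each point $(x,t)\in M_s$. In a real local trivialisation, $s_{x'}$ is therefore injective on a fixed neighbourhood of $t$ in $F(\C)$, for all $x'$ near $x$. Non-real zeros come in conjugate pairs, so we obtain the following.

\smallskip
$(*)$ There is a neighbourhood of $M_s$ in $K$ in which all zeros of $s$ are real. The same neighbourhood serves for every section $s'$ such that $s'_x$ is uniformly close to $s_x$ near $\pi(M_s)$.

\smallskip
\emph{Step 1: killing the obstruction.} By $(*)$ and Lemma \ref{gen}, the morphism $g_s$ is generic, and $\Gamma_0=\Gamma(g_s)$ is compact and disjoint from $A\cup\pi(M_s)$. The real points of the image of $g_s$ are those of $\pi(M_s)$, where the image is smooth, and those of $\Gamma_0$, where it has two transverse sheets. Hence $\Gamma_0$ is the real locus of the singular set of the image, and this singular set is smooth of dimension $d-c$ along $\Gamma_0$. So $[\Gamma_0]\in\Lambda$. We may therefore choose $I\subseteq\{1,\dots,p\}$ such that
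\[
\Gamma=\Gamma_0\sqcup\bigsqcup_{i\in I}\Gamma_i
\]
is null-homologous in $X(\R)$. Let $W^-$ be the union of $W$ and those $W_i$ with $i\notin I$, and put
\[
\Omega=X(\R)\setminus\bigl(\pi(W^-(\C))\cup\pi(M_s)\bigr).
\]
Then $\Gamma\subset\Omega$, using (e) for the $\Gamma_i$. The complement of $\Omega$ is a closed semialgebraic set of codimension at least $3$, and $\dim\Gamma\leq1$. So $\Gamma$ is null-homologous in $\Omega$.

\smallskip
\emph{Step 2: cancelling topologically.} For $x\in\Omega\setminus\Gamma$ the section $s_x$ has no zeros. For $x\in\Gamma$ it has exactly one conjugate pair, by (d) and (e). At these zeros $s|_K$ is transverse to zero. Over $\Gamma_0$ this is (c), and over $\Gamma_i$ it holds because $g_i$ is generic and $ds$ is invertible.

Since $n\leq2c+1$, this transversality forces the derivative along $F$ to be injective. So $x\mapsto s_x$ maps $\Omega$ to $U_0$, transversely to $\Sigma$, and the preimage of $\Sigma$ is $\Gamma$. Corollary \ref{cancel} gives a smooth map $u\co X(\R)\to U$ which takes $\Omega$ into $U_1$ and satisfies $u(x)=s_x$ outside a compact subset of $\Omega$.

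\smallskip
\emph{Step 3: returning to algebraic sections.} At points of $\Omega$ the sheaf $\pi_*(\I_{W^-}\otimes E(l))$ is locally free with fibre $U$. Choose generating sections $\chi_k$ of an even twist of this sheaf. Then
\[
u(x)=s_x+\sum_ka_k(x)\chi_k(x),
\]
where the $a_k$ are $C^\infty$ functions on $X(\R)$ with compact support in $\Omega$.

Let $\widetilde V$ now denote the blow-up of $W^-$, and let $\widetilde K\subset\widetilde V(\C)$ be the preimage of $K$, which is compact. The right-hand side above defines a continuous section of $E(l)(-D)$ on $\widetilde K$. Its zero set is exactly $M_s$. Indeed it has no zeros over $\Omega$, and elsewhere it equals $s$, which has no zeros on $D\cap\widetilde K$.

Approximate the $a_k$ in the $C^\infty$ topology by quotients of forms on $X$ by powers of $v_X$, and clear denominators. This gives
\[
s'\in H^0\bigl(V,\I_{W^-}\otimes E(l)\otimes\pi^*\OO_X(e)\bigr),\qquad e\geq0\text{ even}.
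\]
After a small perturbation, $s'$ satisfies Lemma \ref{gen}(a). Let $W'\subset\widetilde V$ be its residual variety. If the approximation is close enough, compactness and $(*)$ show that $W'(\C)\cap\widetilde K$ consists of real points, and is a small perturbation $M_{s'}$ of $M_s$.

The fibre of the proper morphism $W'\to X$ over a real point is thus empty or a single reduced point. So this morphism is a closed immersion over a neighbourhood of $X(\R)$. Its image $Y$ is therefore smooth along $Y(\R)=\pi(M_{s'})$, which proves (A).

In the second case $Y(\R)$ is empty. The argument for \eqref{class} applies to $s'$, since $e$ is even, and gives
\[
0\equiv-\pi_*[W']\equiv\pi_*[W^-]\equiv g_*[W].\qedhere
\]
\end{proof}

\subsection{Counterexamples with $d=c$}

The union of the two coordinate planes in $\R^c\times\R^c$ can be made into a submanifold by a change near the origin. We replace it by
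\[
\{(a(t)x,b(t)x)\mid x\in S^{c-1},\ t\in\R\},
\]
where $(a,b)$ is an embedded curve in the positive quadrant which avoids the origin and follows the two axes outside a compact set. This operation is a $0$-surgery, so it does not change the bordism class of an immersion. Applying it to the two factors of $T^c\times T^c$, where $T^c=\PP^1(\R)^c$, gives a submanifold $M_0\cong T^c\#T^c$.

For a smooth projective variety $W$ of dimension $k$, put $s_k(W)=\deg c_k(-T_W)$. Rees and Thomas \cite[Theorem 3]{RT} proved that $s_k(W)$ is even if $k\geq1$, and is divisible by $4$ if $\alpha(k+1)\geq3$. Combining this with the double point formula is Benoist's method \cite{Be}. The new ingredient in the next result is the example.

\begin{prop}\label{mid}
If $\alpha(c+1)\geq3$, then $M_0$ satisfies {\rm(B)} but not {\rm(A)} in $X=(\PP^1)^{2c}$.
\end{prop}
\begin{proof}
Property (B) holds by construction. Suppose that $Y$ has dimension $c$ and is smooth along $Y(\R)$, and that $Y(\R)$ is homologous to $M_0$. Let $h_1,\dots,h_{2c}$ be the standard generators of $\CH^*(X)$. The map $\cl_\R$ identifies $\CH^*(X)/2$ with $H^*(X(\R))$, so $[Y]$ is congruent modulo $2$ to $h_1\cdots h_c+h_{c+1}\cdots h_{2c}$. The intersection form is even, and it follows that $[Y]^2$ is $2$ modulo $4$.

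Let $g\co W\to Y$ be a resolution which is an isomorphism over the smooth locus, and put $N=g^*T_X-T_W$. The $i$-th coordinate of $g$ is given by two sections of a line bundle $L_i$. Their wedge product is a section of $\det L_i^{[2]}$ on the Hilbert scheme $W^{[2]}$, which has dimension $2c$. The common zeros of these $2c$ sections are the subschemes of length $2$ which $g$ contracts to a point. None of these is real, because $g$ is an isomorphism over $Y(\R)$. Hence the product of the classes $c_1(L_i^{[2]})$ has even degree.

The pull-back of this product to the blow-up of $W\times W$ along the diagonal, which is a double cover of $W^{[2]}$, is the double point class of $g$. The algebraic form of Herbert's double point formula \cite[Theorem 9.3]{Fu} now gives
\[
[Y]^2=\deg c_c(N)\pmod4.
\]
Since $c(X)=\prod(1+2h_i)$, we have
\[
\deg c_c(N)=s_c(W)+2\sum_is_{c-1}(W_i)\pmod4,
\]
where $W_i$ is a general fibre of the $i$-th coordinate of $g$. By the theorem of Rees and Thomas this is $0$ modulo $4$, a contradiction.
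\end{proof}

\subsection{Counterexamples with $d=c+2$}

Let $c\geq3$ be odd. Let $B$ be the smooth affine surface
\[
x^2+y^2=-(w^2-1)(w^2-4),\qquad w\neq0.
\]
Its real locus consists of two spheres, $B^+$ where $w>0$ and $B^-$ where $w<0$. Let $B'\to B$ be the \'etale double cover $t^2=\varphi$, where $\varphi$ is either $w$ or $-1$. Let $L$ be the line bundle on $B'$ associated with the curve $\{w=-1,\ x=ty\}$.

Over $B^-$ the cover has two conjugate sheets. The curve meets the sheet $\operatorname{Im}t>0$ transversely in one point. Hence the restriction of $c_1(L)$ to this sheet is a generator $\omega$ of $H^2(B^-;\Z)$.

Put $X'=\PP(\OO\oplus L)\times(\PP^1)^{c-1}$, a bundle over $B'$. It has a section $e$, given by the section of $\PP(\OO\oplus L)$ with normal bundle $L$ and a real point in each remaining factor. Let $X^\circ\to B$ be the Weil restriction of $X'$. Its fibre over a point is the product of the two fibres of $X'$ above that point. Since $X^\circ(\R)$ is compact, a smooth projective compactification $X$ of $X^\circ$ has no further real points. The dimension of $X$ is $2c+2$.

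Let $P$ and $X^-$ be the parts of $X(\C)$ and $X(\R)$ over $B^-$. Then $X^-$ is a bundle over $B^-$ with fibre $(S^2)^c$, so it is an orientable manifold of dimension $2c+2$.

Let $\xi_1,\dots,\xi_c\in H^2(P;\Z)$ be the classes of the divisors defining $e$ in the factor with $\operatorname{Im}t>0$, and let $\eta_1,\dots,\eta_c$ be those in the other factor. Then $H^*(P;\Z)$ is free on the monomials $\xi_I\eta_J$ and $\omega\xi_I\eta_J$, for $I,J\subseteq\{1,\dots,c\}$, and
\[
\omega^2=0,\qquad\xi_1^2=\omega\xi_1,\qquad\eta_1^2=-\omega\eta_1,\qquad\xi_i^2=\eta_i^2=0\quad(i\geq2).
\]
Let $\tau$ act on $H^{2k}(P;\Z)$ as $(-1)^k$ times conjugation. It interchanges $\xi_i$ and $\eta_i$, sends $\omega$ to $-\omega$, and fixes the classes of cycles defined over $\R$. On $X^-$ we have $\eta_i=-\xi_i$.

If $Y$ is a cycle of codimension $c$ on $X$, its class restricts on a fibre to a sum $\sum y_{I,J}\xi_I\eta_J$ with $y_{I,J}=y_{J,I}$. Transport along paths in $B(\C)$ can at most interchange $\xi$ and $\eta$, so the coefficients are the same in every fibre. Define
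\[
\theta(Y)=\sum y_{I,J}\in\Z_2,
\]
where the sum is over the unordered pairs $\{I,J\}$ of complementary subsets of $\{1,\dots,c\}$.

\begin{lem}\label{theta}
If a subvariety $Y\subset X$ of codimension $c$ does not meet $X^-$, then $\theta(Y)=0$.
\end{lem}
\begin{proof}
Let $\rho\co H^{2c+2}(P;\Z)\to\Z$ be evaluation on $X^-$. Since $c+1$ is even, $\rho\tau=\rho$. The $\tau$-invariant classes of this degree are spanned by the classes $a+\tau a$ and the monomials $\xi_I\eta_I$ with $|I|=(c+1)/2\geq2$. These monomials vanish on $X^-$, since $I$ contains some $i\geq2$. Thus $\rho$ is even on invariant classes.

No monomial in $H^{2c}(P;\Z)$ is fixed by $\tau$, because $c$ is odd. So $[Y]|_P=a+\tau a$ for some $a$. Let $a'$ be an integral lift of $Sq^2a$.

Take a resolution $g\co W\to Y$, and let $z=g_*c_1(g^*T_X-T_W)$. This is an invariant integral lift of $Sq^2[Y]$. It is supported on $Y$, so $\rho(z)=0$. On $P$ we have $z=a'+\tau a'+2z'$ with $z'$ invariant, and therefore $\rho(a')=-\rho(z')$ is even.

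On the other hand, $Sq^2$ kills the monomials containing $\omega$. It multiplies $\xi_I\eta_J$ by $\omega$ if $1$ lies in exactly one of $I$ and $J$, and kills it otherwise. For $|I|+|J|=c$, the integer $\rho(\omega\xi_I\eta_J)$ is $\pm1$ if $I$ and $J$ are complementary, and $0$ if they are not. So modulo $2$, $\rho(a')$ is the sum of the coefficients of $a$ over ordered complementary pairs. This sum is $\theta(Y)$.
\end{proof}

\begin{prop}\label{above}
If $c\geq3$ is odd, then $\App(c,c+2)$ and $\Ker(c,c+2)$ both fail.
\end{prop}
\begin{proof}
The pull-back of $X^\circ$ to $B'$ is the fibre product of $X'$ and its image under the covering involution. Let $W^\circ$ be the product of the section $e$ with the second factor. Its real locus is compact. So the projection $W^\circ\to X^\circ$ extends to a morphism $g\co W\to X$, where $W$ is smooth and projective of dimension $c+2$ and has no further real points. The cycle $g_*[W]$ restricts on each fibre to
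\begin{equation}\label{fibre}
\xi_1\cdots\xi_c+\eta_1\cdots\eta_c,
\end{equation}
so $\theta(g_*[W])=1$.

If $\varphi=-1$, then $W(\R)=\emptyset$ and $\cl_\R(g_*[W])=0$. By Lemma \ref{theta}, $g_*[W]$ is not a combination of subvarieties without real points.

If $\varphi=w$, the cover $B'$ has two real sheets over the sphere $B^+$. The part of $X(\R)$ over $B^+$ is diffeomorphic to $B^+\times T^c\times T^c$, and $W(\R)$ maps to the product of $B^+$ with the two factors $T^c$. So $M=B^+\times M_0$ satisfies (B).

Suppose that $Y$ is smooth along $Y(\R)$ and that $Y(\R)$ approximates $M$. A fibre over a point of $B^+$ is $(\PP^1)^{2c}$ with its standard real structure. Hence $\cl_\R(Y)$ determines the coefficients $y_{I,J}$ modulo $2$, and they agree modulo $2$ with those of \eqref{fibre}. So $\theta(Y)=1$. But $Y$ does not meet $X^-$, which contradicts Lemma \ref{theta}.
\end{proof}

\subsection{Conclusion}

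\begin{proof}[Proof of Theorem \ref{main}]
The cases $c=1$ and $d<c$ are in Theorem \ref{Ben}. Suppose that $c+1\geq4$ is a power of $2$ and that $c\leq d\leq c+1$. Then $\App(c,d)$ is the first assertion of Proposition \ref{pos}. Ischebeck and Sch\"ulting \cite[Main Theorem 4.3]{IS} proved that the kernel of $\cl_\R$ is generated by integral subvarieties whose real points are not Zariski dense. A resolution of such a subvariety has no real points, so $\Ker(c,d)$ follows from the second assertion.

Next, a counterexample for $(c,d)$ gives one for $(c,d+1)$ on multiplying by $\PP^1$. Indeed, an algebraic approximation of $M\times\PP^1(\R)$ submerses onto $\PP^1(\R)$, and its fibres are algebraic approximations of $M$. Likewise, an expression for the class of $Z\times\PP^1$ in terms of subvarieties without real points restricts to one for the cycle $Z$ on a general real fibre.

Finally let $d\geq c\geq2$. If $\alpha(c+1)\geq2$, both assertions fail by Theorem \ref{Ben} and Proposition \ref{mid}. If $\alpha(c+1)=1$ and $d\geq c+2$, both fail by Proposition \ref{above}.
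\end{proof}

\begin{cor}
If $d+1$ is a power of $2$ and $\dim X=2d$, then $\CH_d(X)$ is generated by subvarieties which are smooth along their real loci.
\end{cor}
\begin{proof}
Let $g\co W\to X$ be a resolution of a $d$-dimensional subvariety. Deform $g(\R)$ to a self-transverse immersion and remove its double points as in \S5.2. By $\App(d,d)$, the resulting submanifold is approximated by some $Y(\R)$. Then $g_*[W]-[Y]$ lies in the kernel of $\cl_\R$, and $\Ker(d,d)$ applies.
\end{proof}

\textbf{Examples}

\textbf{(i)} In codimension $3$, bordism is the only obstruction to approximation for all submanifolds of dimension $d$ exactly when $d\leq4$.

\textbf{(ii)} Property (B) always holds in projective space \cite[p.~103]{BT}, and Kucharz and van Hamel \cite[p.~269]{KvH} ask whether (A) does. Theorem \ref{main} gives a positive answer in codimension $c=2^k-1$ for dimensions $c$ and $c+1$. This covers $3$-manifolds in $\PP^6(\R)$ and $4$-manifolds in $\PP^7(\R)$.

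\end{document}
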